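\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\defi}[1]{{\upshape\sffamily #1}}
\newcommand{\K}{\bb{K}}
\newcommand{\OO}{\mc{O}}
\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{equations*}{Theorem on the Number of Defining Equations}
\newtheorem*{lefschetz*}{Theorem on the Topology of Projective Algebraic Sets}
\newtheorem*{fibers*}{Theorem on the Fibers of Minimal Models}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
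\numberwithin{equation}{section}

\begin{document}

\title{Arithmetic rank and the degrees of defining equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14M10, 13D45; Secondary 14E30, 14M12}
\keywords{Arithmetic rank, analytic spread, determinantal ideals, minimal models}

\begin{abstract}
Let $X$ be an affine algebraic set in characteristic zero, defined by equations of degree at most $d$, whose components have codimension at most $c$. We prove that near each of its points $X$ is the intersection of $d(c-1)+1$ hypersurfaces. The bound does not depend on the number of variables, the number of equations, or the singularities of $X$. For every $c$ and $d$ it is attained by the maximal minors of a generic matrix. We also obtain a sharp answer to Stillman's question up to radical, valid for all powers of an ideal at once, and a sharp homotopy theorem of Barth--Larsen type for arbitrary projective algebraic sets. The equations are constructed by means of the minimal model program.
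\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a field $\K$ of characteristic zero, the polynomial ring $S=\K[x_1,\cdots,x_n]$, and a non-zero proper ideal $I\subset S$ with zero locus $X$. The \defi{arithmetic rank} $\ara(I)$ is the least number of elements that generate $I$ up to radical. It is bounded below by the \defi{cohomological dimension} $\cd(I)$, the largest $j$ with $H^j_I(S)\neq 0$. Our goal is to bound the arithmetic rank from above, at every point of $X$, using only the degrees of the generators of $I$ and its \defi{big height} $c$, which is the largest codimension of a component of $X$.

Determinantal ideals show that good homological properties do not keep the arithmetic rank close to $c$. The ideal of $p\times p$ minors of a generic $a\times b$ matrix is prime and perfect, yet it has many non-zero local cohomology modules, all of which were computed by Raicu and Weyman \cite{RW}. The last one has cohomological degree $ab-p^2+1$, and this number is also the arithmetic rank, by Bruns and Schw\"anzl \cite{BS}. For the maximal minors of a $d\times(d+c-1)$ matrix, which have degree $d$ and generate an ideal of height $c$, the number equals $d(c-1)+1$. Our main result says that this is the worst case among all ideals. To state it, choose generators of $I$ of degrees $d=d_1\geq d_2\geq\cdots\geq d_q$. Krull's height theorem gives $q\geq c$, and we let
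\begin{equation}\label{eq:r}
r=\min\{\,d(c-1)+1,\ d_1+\cdots+d_c\,\}.
\end{equation}

\begin{equations*}[Theorem~\ref{thm:main}]
For every prime $\mf p\supset I$ we have $\ara(I_{\mf p})\leq r$. More precisely, there is an ideal $J\subset S$ with $\sqrt{J}=\sqrt{I}$ such that
\begin{itemize}
\item[(a)] the analytic spread of $J_{\mf p}$ is at most $r$ for every prime $\mf p\supset I$;
\item[(b)] $\pd_S(S/J^l)\leq r$ for every $l\geq 1$.
\end{itemize}
\end{equations*}

The classical upper bound for the arithmetic rank is the number $n$ of variables \cite{EE}. The vanishing theorems of Faltings \cite{Fal} and of Dao and Takagi \cite{DT} concern the smaller invariant $\cd(I)$, and their bounds also grow with $n$. The bounds known to us that are independent of $n$ involve either the number of generators of $I$ or the degree of $X$, and the latter can be as large as $d^c$. Exact values have been found for special families, recently for classical nullcones and certain residual intersections \cite{BMS,BPW}.

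The quantities in (\ref{eq:r}) resemble those in the regularity bound of Bertram, Ein and Lazarsfeld \cite{BEL}, which assumes that $X$ is the cone over a smooth variety. In positive characteristic, Zhang \cite{Zha} bounded the heights of the associated primes of $H^j_I(S)$ by $d_1+\cdots+d_q$. This led him to propose the same sum as a bound for $\pd_S(S/I)$, in answer to Stillman's question. McCullough \cite{McC} disproved the proposal by exhibiting exponential growth, and Ananyan and Hochster \cite{AH} later showed that some bound exists. Part (b) says that in characteristic zero Zhang's bound is correct up to radical, that only the $c$ largest degrees are needed, and that it then holds for all powers.

The reader should keep in mind that the bound on the arithmetic rank is local. When $I$ is homogeneous, it provides $r$ polynomials that define the cone $X$ in a Zariski neighborhood of its vertex. We do not claim that they can be chosen homogeneous, or that $r$ polynomials suffice on the whole affine space. Equations near the vertex are nevertheless enough to control the topology of a projective set.

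\begin{lefschetz*}[Theorem~\ref{thm:lefschetz}]
Let $X\subsetneq\bb P^N_{\bb C}$ be a non-empty closed subset defined by forms of degree at most $d$, whose components have codimension at most $c$. Then
\[\pi_i(\bb P^N,X)=0\quad\text{for }i\leq N-d(c-1)-1.\]
\end{lefschetz*}

For $d=2$ the range is $i\leq N-2c+1$. This is exactly the range in the Barth--Larsen theorem for smooth varieties \cite{Lar} and for local complete intersections \cite{FL}. That theorem therefore holds for every intersection of quadrics, however singular or reducible. Maximal minors show that the range is optimal for all $c\geq 1$ and $d\geq 2$.

The idea of bounding $\ara(I)$ by the analytic spread of another ideal with the same radical goes back at least to Cowsik \cite{Cow}, who used symbolic powers, and it was developed by Dao and Monta\~no \cite{DM}. The obstacle is that symbolic Rees algebras need not be finitely generated. We use instead the relative canonical ring of the linear system that defines $X$, weighted by a coefficient slightly larger than $c-1$. This ring is finitely generated by Birkar, Cascini, Hacon and McKernan \cite{BCHM}, and it yields an ideal $J$ with the correct radical. The analytic spread of $J$ is controlled by the following result, which is the heart of the paper.

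\begin{fibers*}[Theorem~\ref{thm:fibers}]
Let $f:Y\to\bb P^n_{\bb C}$ be a projective birational morphism, and let $(Y,\Delta)$ be a $\bb Q$--factorial klt pair with $K_Y+\Delta$ nef over $\bb P^n$. Then every fiber of $f$ has dimension at most $\deg(f_*\Delta)$.
\end{fibers*}

To prove it we create a non-klt locus inside a fiber, run a second minimal model program, and show that no step of this program can touch the locus. Weighted linear systems, and the device of violating the Koll\'ar--Shokurov connectedness theorem by adding a disjoint hyperplane, are familiar from birational rigidity (see \cite{Cor} for that circle of ideas).

In Section~\ref{sec:prelim} we collect the facts that we need about analytic spread, singularities of pairs, and minimal models. Section~\ref{sec:fibers} contains the bound on fibers, and Section~\ref{sec:ideals} translates it into a statement about ideals. We prove the main theorem in Section~\ref{sec:equations} and its topological consequence in Section~\ref{sec:topology}.

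\section{Preliminaries}\label{sec:prelim}

\subsection{Analytic spread {\cite[Ch.~5, 8]{HS}}}\label{subsec:spread}
Let $J\subset S$ be a non-zero ideal and let $\mf p\supset J$ be a prime. The \defi{analytic spread} $\ell(J_{\mf p})$ is one more than the dimension of the fiber over $\mf p$ of the blow-up of $J$. The residue field of $S_{\mf p}$ is infinite, so $J_{\mf p}$ has a reduction generated by $\ell(J_{\mf p})$ elements. A reduction has the same radical as the ideal, hence
\begin{equation}\label{eq:chain}
\cd(J_{\mf p})\leq\ara(J_{\mf p})\leq\ell(J_{\mf p}).
\end{equation}
Extending the ground field does not affect the big height of an ideal, the equality of two radicals, the projective dimension of a module, or the maximal dimension of a fiber of a blow-up.

\subsection{Singularities of pairs {\cite{KM}, \cite[Ch.~9]{Laz}}}\label{subsec:pairs}
From here to the end of Section~\ref{sec:ideals} the ground field is $\bb C$. A \defi{pair} $(Y,\Theta)$ consists of a normal variety and an effective $\bb Q$--divisor such that $K_Y+\Theta$ is $\bb Q$--Cartier. We write $a(E;Y,\Theta)$ for the discrepancy of a prime divisor $E$ over $Y$, and the pair is \defi{klt} if all discrepancies are greater than $-1$. The points near which the pair is not klt form a closed set $\Nklt(Y,\Theta)$, which contains every prime divisor whose coefficient in $\Theta$ is at least $1$. By Bertini's theorem on a log resolution, a klt pair stays klt when we add general members of base point free linear systems with coefficients less than $1$.

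We will use the Koll\'ar--Shokurov connectedness theorem in the following form.

\begin{theorem}[{\cite[Thm.~17.4]{Kol}}]\label{thm:connected}
Let $(Y,\Theta)$ be a pair and let $\varphi:Y\to T$ be a projective surjective morphism with connected fibers onto a normal variety. If $-(K_Y+\Theta)$ is $\varphi$--ample, then the intersection of $\Nklt(Y,\Theta)$ with any fiber of $\varphi$ is connected or empty.
\end{theorem}

The next lemma is a case of Skoda's theorem. We include the standard argument \cite[\S9.6]{Laz}.

\begin{lemma}\label{lem:skoda}
Let $(Y,\Delta)$ be a klt pair, and let $\mf c\subset\OO_Y$ be an ideal sheaf whose zero locus has an irreducible component $F$ of codimension $s\geq 1$. There is a prime divisor $E$ over $Y$ with
\[a(E;Y,\Delta)-s\cdot\ord_E(\mf c)\leq -1.\]
\end{lemma}

\begin{proof}
After shrinking $Y$ around the generic point of $F$, we may assume that $\mf c$ has a reduction $(h_1,\cdots,h_s)$. Let $g:Z\to Y$ be a log resolution of $\Delta$ and $\mf c$, with $\mf c\OO_Z=\OO_Z(-G)$. Since $(Y,\Delta)$ is klt, the divisor $B=\lceil K_Z-g^*(K_Y+\Delta)\rceil$ is effective and exceptional, so $g_*\OO_Z(B)=\OO_Y$. The $h_i$ generate $\OO_Z(-G)$, so we have an exact Koszul complex
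\[0\to\OO_Z(B)\to\OO_Z(B-G)^{\oplus s}\to\cdots\to\OO_Z(B-(s-1)G)^{\oplus s}\to\OO_Z(B-sG)\to 0.\]
As $-G$ is $g$--nef, its terms have no higher direct images, by relative Kawamata--Viehweg vanishing. The last map therefore remains surjective after applying $g_*$, and $g_*\OO_Z(B-sG)\subset\mf c$. In particular $B-sG$ is not effective, and we take for $E$ a component with negative coefficient.
\end{proof}

For a prime divisor $E$ over $\bb A^n$ we abbreviate $k_E=a(E;\bb A^n,0)$. We write $\mc J(\mf a^t)$ for the multiplier ideal of an ideal $\mf a\subset S$ with exponent $t$. It consists of the $u\in S$ such that $\ord_E(u)\geq\lfloor t\cdot\ord_E(\mf a)\rfloor-k_E$ for all prime divisors $E$ on a log resolution, and similarly for products of several ideals. The summation formula of Takagi \cite{Tak}, in the form given by Jow and Miller \cite[Cor.~2]{JM}, states that for non-zero ideals $\mf a_i$
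\begin{equation}\label{eq:summation}
\mc J\big((\mf a_1+\cdots+\mf a_q)^t\big)=\sum_{\substack{t_1+\cdots+t_q=t\\ t_i\geq 0}}\mc J(\mf a_1^{t_1}\cdots\mf a_q^{t_q}).
\end{equation}

\subsection{Minimal models {\cite{BCHM}}}\label{subsec:mmp}
Part (a) below is \cite[Thm.~1.2]{BCHM} combined with the base point free theorem. It applies because every divisor is big relative to a birational morphism. Part (b) is the minimal model program with scaling \cite[Cor.~1.4.2]{BCHM}.

\begin{theorem}\label{thm:mmp}
(a) Let $\mu:W\to\bb P^n$ be a projective birational morphism and let $(W,\Delta_W)$ be a $\bb Q$--factorial klt pair. There is a birational contraction $W\dashrightarrow Y$ over $\bb P^n$, with $Y$ projective and $\bb Q$--factorial, such that the push-forward $\Delta$ of $\Delta_W$ makes $(Y,\Delta)$ klt and $K_Y+\Delta$ nef over $\bb P^n$. The $\OO_{\bb P^n}$--algebra
\[\bigoplus_{m\geq 0}\mu_*\OO_W(\lfloor m(K_W+\Delta_W)\rfloor)\]
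is finitely generated. Its relative $\Proj$, denoted $Y^{\mathrm{can}}$, is the image of $Y$ under a birational morphism over $\bb P^n$, and it underlies a klt pair.

(b) Let $Y$ be projective and $\bb Q$--factorial, and let $B,C$ be effective $\bb Q$--divisors such that $B$ is big, $(Y,B+C)$ is klt, and $K_Y+B+C$ is nef. There is a finite sequence of divisorial contractions and flips
\[Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_\nu\]
of projective $\bb Q$--factorial varieties such that either $K_{Y_\nu}+B_\nu$ is nef, in which case $K_Y+B$ is pseudo-effective, or $Y_\nu$ has an extremal contraction of fiber type. Here subscripts denote push-forwards. For each extremal contraction $\varphi_i:Y_i\to T_i$ that occurs, including the one of fiber type, both $-(K_{Y_i}+B_i)$ and $C_i$ are $\varphi_i$--ample.
\end{theorem}

The assertion about $C_i$ reflects the scaling: the contracted ray is negative for $K_{Y_i}+B_i$, and it is trivial for $K_{Y_i}+B_i+\lambda_iC_i$ for some $\lambda_i>0$.

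\section{Fibers of minimal models over projective space}\label{sec:fibers}

In this section we bound the fibers of a relative minimal model by the degree of its boundary. The example to keep in mind is the blow-up of a point in $\bb P^n$, with $\Delta$ the strict transform of a divisor. Relative nefness forces that divisor to have multiplicity at least $n-1$ at the point, so its degree is at least the dimension of the exceptional fiber.

\begin{theorem}\label{thm:fibers}
Let $f:Y\to\bb P^n$ be a projective birational morphism, and let $(Y,\Delta)$ be a $\bb Q$--factorial klt pair such that $K_Y+\Delta$ is $f$--nef. For every $x\in\bb P^n$ we have
\[\dim f^{-1}(x)\leq\deg(f_*\Delta).\]
\end{theorem}

\begin{proof}
We may assume that $n\geq 2$, and by semicontinuity that $x$ is a closed point. Let $F$ be an irreducible component of $f^{-1}(x)$ and let $s=n-\dim F\geq 1$. Choose a hyperplane $L$ not containing $x$ and put $H=f^*L$. We will show that
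\begin{equation}\label{eq:pseff}
K_Y+\Delta+(s+1)H\text{ is pseudo-effective}.
\end{equation}
This suffices, since $H$ is nef and intersecting with $H^{n-1}$ gives
\[0\leq -(n+1)+\deg(f_*\Delta)+(s+1)=\deg(f_*\Delta)-\dim F.\]

\emph{A non-klt locus inside the fiber.} Take $M>s$ general hyperplanes $L_1,\cdots,L_M$ through $x$, and let
\[\Gamma=\frac{s}{M}\sum_{j=1}^M f^*L_j\sim_{\bb Q}sH,\qquad V=\Nklt(Y,\Delta+\Gamma).\]
Bertini's theorem gives $V\subset f^{-1}(x)$. Let $\mf c=\mf m_x\OO_Y$, where $\mf m_x$ is the ideal sheaf of $x$. Every prime divisor $E$ over $Y$ satisfies $\ord_E(\Gamma)\geq s\cdot\ord_E(\mf c)$, so $V$ is non-empty by Lemma~\ref{lem:skoda}. We now set
\[\Theta=\Delta+\Gamma+H\sim_{\bb Q}\Delta+(s+1)H.\]
The support of $H$ is disjoint from $f^{-1}(x)$, so $V=\Nklt(Y,\Theta)\setminus\Supp H$. Thus $V$ is both open and closed in $\Nklt(Y,\Theta)$.

\emph{A minimal model program.} By the cone theorem \cite[Thm.~3.7]{KM}, every $(K_Y+\Delta)$--negative extremal ray is spanned by a curve $\gamma$ with $-(K_Y+\Delta)\cdot\gamma\leq 2n$. Such a curve is not contracted by $f$, because $K_Y+\Delta$ is $f$--nef, and therefore $H\cdot\gamma\geq 1$. It follows that $K_Y+\Delta+2nH$ is nef. Since $H$ is base point free, we can choose effective $\bb Q$--divisors
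\[A\sim_{\bb Q}(s+1)H,\qquad C\sim_{\bb Q}2nH\]
with $(Y,\Delta+A+C)$ klt. As $H$ is big and nef, Theorem~\ref{thm:mmp}(b) applies to $B=\Delta+A$ and $C$. Write $\Theta_i,H_i$ for the push-forwards of $\Theta,H$ to $Y_i$. Then $B_i\sim_{\bb Q}\Theta_i$ and $C_i\sim_{\bb Q}2nH_i$, so for each contraction $\varphi_i$ of the program
\begin{equation}\label{eq:ample}
-(K_{Y_i}+\Theta_i)\text{ and }H_i\text{ are }\varphi_i\text{--ample}.
\end{equation}
Moreover, $H_i$ is an effective divisor with integer coefficients and $\Theta_i\geq H_i$, so
\begin{equation}\label{eq:Hnklt}
\Supp H_i\subset\Nklt(Y_i,\Theta_i).
\end{equation}

\emph{The program avoids $V$.} We prove by induction on $i$ the following statement:
\begin{equation}\label{eq:induction}
\Nklt(Y_i,\Theta_i)\text{ has a non-empty open and closed subset }V_i\text{ disjoint from }\Supp H_i.
\end{equation}
For $i=0$ we take $V_0=V$. Assume (\ref{eq:induction}), and let $\Phi$ be a fiber of $\varphi_i$ of positive dimension. By (\ref{eq:ample}), $\Phi$ meets $\Supp H_i$. By (\ref{eq:Hnklt}), the set $\Phi\cap\Nklt(Y_i,\Theta_i)$ therefore has a point outside $V_i$. This set is connected, by (\ref{eq:ample}) and Theorem~\ref{thm:connected}. Since $V_i$ is open and closed in the non-klt locus, we get $\Phi\cap V_i=\emptyset$.

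The fibers of $\varphi_i$ that meet $V_i$ are thus zero-dimensional. Consequently $\varphi_i$ is not of fiber type, and by Zariski's main theorem it is an isomorphism near $V_i$. The map $Y_i\dashrightarrow Y_{i+1}$ then restricts to an open immersion on a neighborhood of $V_i$. Let $V_{i+1}$ be the image of $V_i$. It is open in $\Nklt(Y_{i+1},\Theta_{i+1})$ and disjoint from $\Supp H_{i+1}$, because both conditions can be checked on that neighborhood. It is closed because $V_i$ is complete. This proves (\ref{eq:induction}) for $i+1$.

We have seen along the way that no contraction of fiber type occurs. By Theorem~\ref{thm:mmp}(b), $K_Y+B$ is pseudo-effective, which is (\ref{eq:pseff}).
\end{proof}

\section{The ideals $J(\mf a,t)$}\label{sec:ideals}

We next attach an ideal of small analytic spread to any weighted system of polynomials without a common factor. Throughout this section $S=\bb C[x_1,\cdots,x_n]$.

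\begin{theorem}\label{thm:ideals}
Let $\mf a\subset S$ be generated by polynomials of degree at most $e$ whose greatest common divisor is $1$, and let $t>0$ be rational. There is a non-zero ideal $J=J(\mf a,t)\subset S$, possibly the unit ideal, with the following properties.
\begin{itemize}
\item[(a)] $V(J)\subset V(\mf a)$.
\item[(b)] $V(J)$ contains the center of every prime divisor $E$ over $\bb A^n$ with $k_E<t\cdot\ord_E(\mf a)$.
\item[(c)] Every fiber of the blow-up of $J$ has dimension at most $te$.
\item[(d)] $\pd_S(J^l)\leq te$ for all $l\geq 1$.
\end{itemize}
If the given generators of $\mf a$ have coefficients in a subfield $\K_0\subset\bb C$, then $J$ can be chosen to be defined over $\K_0$.
\end{theorem}

\begin{proof}
We may assume that $e$ is the largest degree of a generator, and that $e\geq 1$ (otherwise take $J=S$). Homogenizing the generators to degree $e$ gives forms without a common factor. They generate an ideal sheaf on $P=\bb P^n$ whose zero locus has codimension at least two. Let $\mu:W\to P$ be a projective log resolution of this sheaf, defined over $\K_0$, and let $\OO_W(-G)$ be its inverse image. The divisor $G$ is exceptional. If $L$ is a hyperplane, then $e\mu^*L-G$ is base point free. For $m\geq 1$ with $mt\in\bb Z$ we define
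\begin{equation}\label{eq:Jm}
\mf j_m=\mu_*\OO_W(mK_{W/P}-mtG)\subset\mu_*\OO_W(mK_{W/P})=\OO_P.
\end{equation}
These are non-zero ideal sheaves defined over $\K_0$. We will take $J=H^0(\bb A^n,\mf j_m)$ with $m$ sufficiently large and divisible.

Part (a) holds because $G$ is zero over $\bb A^n\setminus V(\mf a)$. For (b), note that $k_E\geq\ord_E(K_{W/P})$, since $W$ is smooth. Every $u\in J$ therefore satisfies
\[\ord_E(u)\geq m\big(t\cdot\ord_E(G)-\ord_E(K_{W/P})\big)\geq m\big(t\cdot\ord_E(\mf a)-k_E\big)>0,\]
so it vanishes on the center of $E$.

For (c), take $M>t$ general members $D_1,\cdots,D_M$ of $|e\mu^*L-G|$ and let $\Delta_W=\frac tM\sum_j D_j$. The pair $(W,\Delta_W)$ is klt, and
\begin{equation}\label{eq:adjoint}
K_W+\Delta_W\sim_{\bb Q}K_{W/P}-tG+(te-n-1)\mu^*L.
\end{equation}
Let $f:Y\to P$, $\Delta$, and $\pi:Y^{\mathrm{can}}\to P$ be given by Theorem~\ref{thm:mmp}(a). Since $G$ is exceptional, $f_*\Delta=\mu_*\Delta_W$ has degree $te$. By Theorem~\ref{thm:fibers} the fibers of $f$ have dimension at most $te$. The same holds for $\pi$, because $Y\to Y^{\mathrm{can}}$ is surjective.

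By (\ref{eq:adjoint}), in sufficiently divisible degrees the algebra in Theorem~\ref{thm:mmp}(a) is obtained from $\bigoplus_m\mf j_m$ by twisting with the powers of a line bundle on $P$. Finite generation then shows that for $m$ sufficiently divisible we have $\mf j_{ml}=\mf j_m^l$ for all $l\geq 1$, and that $\pi$ is the blow-up of $\mf j_m$. This proves (c).

For (d), write $\OO(1)=\mf j_m\OO_{Y^{\mathrm{can}}}$. By Serre's theorems, after replacing $m$ with a multiple we have $R\pi_*\OO(l)=\mf j_m^l$ for all $l\geq 1$. The variety $Y^{\mathrm{can}}$ underlies a klt pair, so it has rational singularities and is Cohen--Macaulay \cite[Thms.~5.22, 5.10]{KM}. Grothendieck duality for $\pi$ gives
\[\mc Ext^i_P(\mf j_m^l,\omega_P)\simeq R^i\pi_*\big(\omega_{Y^{\mathrm{can}}}\otimes\OO(-l)\big).\]
The right hand side vanishes for $i>te$, by the bound on the fibers of $\pi$. Restricting to $\bb A^n$ we get $\Ext^i_S(J^l,S)=0$ for $i>te$. As $S$ is regular, this means that $\pd_S(J^l)\leq te$.
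\end{proof}

\section{The number of defining equations}\label{sec:equations}

We return to an arbitrary field $\K$ of characteristic zero and prove the main theorem.

\begin{theorem}\label{thm:main}
Let $I\subset S=\K[x_1,\cdots,x_n]$ be a non-zero proper ideal of big height $c$, generated by non-zero polynomials $g_1,\cdots,g_q$ of degrees $d=d_1\geq\cdots\geq d_q$, and let
\[r=\min\{\,d(c-1)+1,\ d_1+\cdots+d_c\,\}.\]
There is an ideal $J\subset S$ with $\sqrt J=\sqrt I$ such that $\ell(J_{\mf p})\leq r$ for all primes $\mf p\supset I$, and $\pd_S(S/J^l)\leq r$ for all $l\geq 1$. In particular $\ara(I_{\mf p})\leq r$ for all primes $\mf p\supset I$.
\end{theorem}

The last assertion follows from the first by (\ref{eq:chain}). The field $\K_0$ generated by the coefficients of the $g_i$ embeds in $\bb C$. By Section~\ref{subsec:spread} we may therefore assume that $\K=\bb C$, provided that the ideal $J$ we construct is defined over $\K_0$. Let $X=V(I)$. The following lemma reduces the theorem to a condition at the generic points of $X$.

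\begin{lemma}\label{lem:criterion}
Let $I'$ be an ideal with $V(I')=X$, generated by polynomials of degree at most $e$ with coefficients in $\K_0$, and let $t>0$ be rational. Suppose that every irreducible component of $X$ of codimension at least two is the center of a prime divisor $E$ over $\bb A^n$ with
\begin{equation}\label{eq:noncanonical}
k_E<t\cdot\ord_E(I').
\end{equation}
Then the conclusions of Theorem~\ref{thm:main} hold with $\lfloor te\rfloor+1$ in place of $r$, for an ideal $J$ defined over $\K_0$.
\end{lemma}

\begin{proof}
Write $I'=h\cdot\mf a$, where $h$ is the greatest common divisor of the generators, taken over $\K_0$. We let $J=h\cdot J(\mf a,t)$. Theorem~\ref{thm:ideals}(a) gives $V(J)\subset X$, and $V(h)$ is the union of the components of $X$ of codimension one. Any other component $Z$ is not contained in $V(h)$, so the corresponding divisor $E$ has $\ord_E(\mf a)=\ord_E(I')$. By Theorem~\ref{thm:ideals}(b) we get $Z\subset V(J)$. Hence $\sqrt J=\sqrt I$.

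The ideals $J$ and $J(\mf a,t)$ have the same blow-up, and their $l$-th powers are isomorphic as $S$--modules. Parts (c) and (d) of Theorem~\ref{thm:ideals} now bound both $\ell(J_{\mf p})$ and $\pd_S(S/J^l)$ by $\lfloor te\rfloor+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We treat the two terms in the minimum separately. Let $Z$ be a component of $X$ of codimension at least two, with prime ideal $I_Z$. Let $E_Z$ be the divisor obtained by blowing up its generic point, so that
\begin{equation}\label{eq:EZ}
k_{E_Z}=\codim Z-1\leq c-1,\qquad\ord_{E_Z}(g_i)\geq 1\text{ for all }i.
\end{equation}

For the first term, take $I'=I$, $e=d$, and $t=c-1+\frac1{2d}$. By (\ref{eq:EZ}), the divisor $E_Z$ satisfies (\ref{eq:noncanonical}). Lemma~\ref{lem:criterion} gives the bound $\lfloor te\rfloor+1=d(c-1)+1$.

For the second term, let $D=d_1+\cdots+d_c$, let $e=d_1d_2\cdots d_q$, and take
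\[I'=(g_1^{e/d_1},\cdots,g_q^{e/d_q}).\]
Formula (\ref{eq:summation}) gives
\[\mc J\big((I')^{D/e}\big)=\sum_{\substack{\lambda_1d_1+\cdots+\lambda_qd_q=D\\ \lambda_i\geq 0}}\mc J(g_1^{\lambda_1}\cdots g_q^{\lambda_q}).\]
We claim that every summand lies in $I_Z$. If some $\lambda_i\geq 1$, then the summand lies in $(g_i)\subset I_Z$. If $\sum_i\lambda_i\geq c$, then by (\ref{eq:EZ}) its elements have positive order along $E_Z$, so it again lies in $I_Z$. In the remaining case we would have $\lambda_i<1$ for all $i$ and $\sum_i\lambda_i<c$, which leads to the contradiction
\[D=\sum_{i=1}^q\lambda_id_i\leq\sum_{i=1}^c\lambda_i(d_i-d_c)+d_c\sum_{i=1}^q\lambda_i<\sum_{i=1}^c(d_i-d_c)+c\,d_c=D.\]

The multiplier ideal $\mc J\big((I')^{D/e}\big)$ thus vanishes on $Z$. This means that there is a prime divisor $E$ over $\bb A^n$, whose center contains $Z$, with
\[k_E+1\leq\frac De\cdot\ord_E(I').\]
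The center of $E$ is irreducible and lies in $X$, so it equals $Z$. Since $X$ has finitely many components, (\ref{eq:noncanonical}) holds for all of them when $t$ is a rational number slightly smaller than $D/e$. For such $t$ we have $\lfloor te\rfloor+1\leq D$, and Lemma~\ref{lem:criterion} finishes the proof.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $I$ be the ideal of maximal minors of the generic $d\times(d+c-1)$ matrix, and let $\mf m$ be the maximal homogeneous ideal. By \cite{BS} or \cite[Thm.~6.1]{RW}, the graded module $H^j_I(S)$ is non-zero for $j=d(c-1)+1$. Hence $\ara(I_{\mf m})\geq j$. For every $J$ with $\sqrt J=I$ we get $\ell(J_{\mf m})\geq j$ from (\ref{eq:chain}), and $\pd_S(S/J^l)\geq j$ for large $l$ from the formula $H^j_I(S)=\varinjlim_l\Ext^j_S(S/J^l,S)$. The number $d(c-1)+1$ is therefore optimal in all three conclusions of Theorem~\ref{thm:main}, for all $c,d\geq 1$.
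\end{remark}

\begin{remark}
One cannot take $J=I$ in general. The submaximal minors of a generic $a\times a$ matrix are algebraically independent, so their ideal has analytic spread $a^2$, while $d(c-1)+1=3a-2$. One also cannot replace big height by height. The ideal $(xy_1,\cdots,xy_k)$ is generated by quadrics and has height one, but its arithmetic rank at the origin is $k$.
\end{remark}

\section{Topology of projective algebraic sets}\label{sec:topology}

We conclude by applying Theorem~\ref{thm:main} at the vertex of a cone.

\begin{theorem}\label{thm:lefschetz}
Let $X\subsetneq\bb P^N_{\bb C}$ be a non-empty closed subset defined by forms of degrees $d=d_1\geq\cdots\geq d_q$. Let $c$ be the largest codimension of a component of $X$, and define $r$ by (\ref{eq:r}). Then
\[\pi_i(\bb P^N,X)=0\quad\text{for }i\leq N-r.\]
In particular, the restriction $H^i(\bb P^N,\bb Z)\to H^i(X,\bb Z)$ is bijective for $i<N-r$ and injective for $i=N-r$.
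\end{theorem}

\begin{proof}
We use Hamm's local Lefschetz theorem (\cite{Ham}, see also \cite{HL}): if an analytic germ at the origin of $\bb C^n$ is the zero set of $r$ holomorphic functions, then its link is $(n-r-2)$--connected. No condition on the codimension or the singularities of the germ is required.

The given forms generate an ideal of big height $c$ in $N+1$ variables. By Theorem~\ref{thm:main}, the affine cone over $X$ is defined near its vertex by $r$ polynomials. Its link $\Lambda\subset S^{2N+1}$ is therefore $(N-r-1)$--connected, so the pair $(S^{2N+1},\Lambda)$ is $(N-r)$--connected. Since $\Lambda$ is the preimage of $X$ under the Hopf fibration $S^{2N+1}\to\bb P^N$, we have $\pi_i(\bb P^N,X)=\pi_i(S^{2N+1},\Lambda)$, and the vanishing follows. The statement on cohomology follows from the relative Hurewicz theorem and the universal coefficient theorem.
\end{proof}

\begin{remark}
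Let $d\geq 2$ and let $X$ be defined by the maximal minors of Remark~\ref{rem:sharp}, so that $N+1=d(d+c-1)$ and $r=d(c-1)+1$. The complement $S^{2N+1}\setminus\Lambda$ is homotopy equivalent to the Stiefel manifold of unitary $d$--frames in $\bb C^{d+c-1}$. This is a closed orientable manifold of dimension $2d(d+c-1)-d^2=N+r$. By duality,
\[H^{N-r+1}(S^{2N+1},\Lambda;\bb Z)\simeq H_{N+r}(S^{2N+1}\setminus\Lambda;\bb Z)\neq 0.\]
The pair $(\bb P^N,X)$ is thus not $(N-r+1)$--connected, so the range in Theorem~\ref{thm:lefschetz} cannot be enlarged.
\end{remark}

\end{document}
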